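\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\rk}{\operatorname{rank}}
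\newcommand{\reg}{\mathrm{reg}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\crys}{\mathrm{crys}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Rational chains and Lyubeznik numbers of $F$-split varieties]{Rational chain connectedness and Lyubeznik numbers of globally $F$-split varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the tangent sheaf of a normal, projective, globally $F$-split variety is generically nef, and that semistable sheaves on such a variety are strongly semistable. There is no restriction on the dimension or on the characteristic. We deduce that globally $F$-regular projective varieties are rationally chain connected, as are all of their proper birational models. We also obtain sharp Bochner-type bounds for globally $F$-split varieties. In the smooth case they control the Lyubeznik numbers up to torsion in $p$-adic cohomology.
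\end{abstract}

\maketitle

\section{Introduction}

Splittings of Frobenius place strong constraints on cohomology. De Stefani, Grifo and N\'u\~nez-Betancourt \cite{DGN} showed that the Lyubeznik numbers of a standard graded $F$-pure ring can be computed from finitely generated modules. They also showed that, for a globally $F$-split Cohen--Macaulay projective variety $X$, these numbers are given by the cohomology of $\OO_X$. This leaves the question of what a Frobenius splitting forces on the variety itself, and hence on these invariants.

Characteristic zero suggests an answer. Globally $F$-split and globally $F$-regular varieties are the analogues of log Calabi--Yau and log Fano varieties \cite{SS}. Complex log Fano varieties are rationally connected \cite{QZhang,HM}. On complex Calabi--Yau manifolds, the Bochner principle bounds the number of holomorphic forms. The known proofs of these facts use Hodge theory or differential geometry. In this paper we prove counterparts of both statements over an algebraically closed field $k$ of characteristic $p>0$. They rest on the following positivity theorem, in which slopes are taken with respect to any ample divisor.

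\begin{theoremx}[see Theorems \ref{ThmStrong} and \ref{ThmNef}]\label{MainNef}
Let $X$ be a normal, projective, globally $F$-split variety. Then:
\begin{enumerate}
\item every semistable sheaf on $X$ is strongly semistable;
\item every torsion-free quotient of the tangent sheaf $T_X$ has nonnegative degree.
\end{enumerate}
\end{theoremx}

In characteristic zero, results like (2) come from the work of Miyaoka \cite{Miy}, Campana and P\u{a}un \cite{CP}, and Ou \cite{Ou}. In characteristic $p$, (2) fails for some smooth Fano varieties (Example \ref{ExFano}). Suppose that $X$ is smooth and $K_X$ is trivial. Then Theorem \ref{MainNef} was known for $p$ large with respect to $\dim X$, by results of Patakfalvi and Zdanowicz \cite{PZ} and Langer \cite{Lan15}.

Mehta and Ramanathan \cite{MR83} showed that (2) implies (1) on smooth varieties. We argue in the opposite order. If a semistable sheaf becomes unstable under Frobenius, the canonical connection produces a subsheaf of $\Omega_X$ of positive degree. We observe that this subsheaf is spanned by exact forms. It therefore defines a purely inseparable cover of $X$, and a Frobenius splitting rules out that cover. This observation is what removes all conditions on $p$. The passage from (1) to (2) then uses foliations, in the manner of Miyaoka and Shepherd-Barron \cite{Miy,SB}.

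Our main application concerns rational curves. Smooth Fano varieties are rationally chain connected in every characteristic \cite{Cam,KMM}. Gongyo, Li, Patakfalvi, Schwede, Tanaka and Zong \cite{GLPSTZ} took up the corresponding problem for globally $F$-regular varieties, and solved it for threefolds with $p\geq 11$ by means of the minimal model program. We solve it in general.

\begin{theoremx}[see Theorem \ref{ThmRCC}]\label{MainRCC}
Every globally $F$-regular projective variety $X$ is rationally chain connected. The same is true of every proper variety that is dominated by $X$, and in particular of every proper birational model of $X$.
\end{theoremx}

The second assertion is stronger than the first when $X$ is singular. For instance, the cone over an elliptic curve is rationally chain connected, but its resolution is not. The proof uses neither resolution of singularities nor the minimal model program. It produces complete curves with ample tangent bundle on a purely inseparable cover of $X$. These curves may have positive genus, and we do not prove that $X$ is rationally connected or separably rationally connected. Separable rational connectedness is asked for, more generally for proper splinters, in \cite{KV}.

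For globally $F$-split varieties we obtain a criterion in the spirit of Mumford's conjecture. A complex analogue appears in \cite{CDP}. Tensor powers below are reflexive.

\begin{theoremx}[see Theorem \ref{ThmCriterion}]\label{MainCriterion}
Let $X$ be a normal, projective, globally $F$-split variety. Then $H^0(X,\Omega_X^{\otimes m})=0$ for all $m\geq1$ if and only if $T_X$ is ample on some complete curve in the smooth locus of $X$. In this case, every proper variety dominated by $X$ is rationally chain connected.
\end{theoremx}

Finally, we return to Lyubeznik numbers. For reducible $F$-split schemes of fixed dimension they can be arbitrarily large (Example \ref{ExSR}). For smooth varieties, only torsion can make them large.

\begin{theoremx}[see Theorems \ref{ThmBochner} and \ref{ThmLyu}]\label{MainLyu}
Let $X$ be a smooth, projective, globally $F$-split variety of dimension $n\geq1$. Let $b_i$ be the rank of $H^i_{\et}(X,\ZZ_p)$, and let $t_i$ be the minimal number of generators of its torsion subgroup. Then:
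\begin{enumerate}
\item $b_i\leq \dim_k H^0(X,\Omega^i_X)\leq\binom{n}{i}$ for all $i$;
\item $\lambda_{0,j}(X)=b_{j-1}+t_{j-1}+t_j\leq \binom{n}{j-1}+t_{j-1}+t_j$ for $2\leq j\leq n$;
\item $|\chi(X,\OO_X)|\leq 2^{n-1}$;
\item if $\chi(X,\OO_X)\neq0$, then $\pi_1^{\et}(X)$ has order at most $2^{n-1}$.
\end{enumerate}
\end{theoremx}

Ordinary abelian varieties attain the bounds in (1) and (2). We do not know how to bound the numbers $t_i$.

\section{Semipositivity for globally $F$-split varieties}

\subsection{Background on slopes and methods in positive characteristic}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, varieties are integral, and $F$ is the absolute Frobenius. Let $X$ be a normal projective variety of dimension $n\geq1$, with function field $K$ and smooth locus $X_{\reg}$.

\begin{definition}
The variety $X$ is \emph{globally $F$-split} if $\OO_X\to F_*\OO_X$ splits. It is \emph{globally $F$-regular} if, for every effective Weil divisor $D$, the map $\OO_X\to F^e_*\OO_X(D)$ splits for some $e\geq1$.
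\end{definition}

The second condition implies the first. It also implies that the section ring of any ample line bundle on $X$ is strongly $F$-regular \cite[Proposition 5.3]{SS}.

\begin{notation}
A \emph{sheaf} on a normal variety is a reflexive coherent sheaf. Quotients, pullbacks, tensor products and exterior powers are always replaced by their double duals. We write $\Omega_X$ for the sheaf of reflexive differentials, and $T_X$ for its dual.
\end{notation}

Thus every construction may be carried out away from a closed subset of codimension at least two. Saturated subsheaves of $E$ correspond to $K$-subspaces of the generic fiber of $E$.

Fix an ample divisor $H$. Set $\deg E=c_1(E)\cdot H^{n-1}$ and $\mu(E)=\deg E/\rk E$. Let $\mu_{\max}(E)$ and $\mu_{\min}(E)$ be the largest and smallest slopes in the Harder--Narasimhan filtration of $E$. Recall that $\Hom(E,E')=0$ if $\mu_{\min}(E)>\mu_{\max}(E')$. The sheaf $E$ is \emph{strongly semistable} if $F^{e*}E$ is semistable for all $e\geq0$. Set
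\[
L_{\min}(E)=\lim_{e\to\infty}\frac{\mu_{\min}(F^{e*}E)}{p^e},\qquad
L_{\max}(E)=\lim_{e\to\infty}\frac{\mu_{\max}(F^{e*}E)}{p^e}.
\]
The first sequence is nonincreasing, and the second is nondecreasing.

\begin{thm}[{\cite[Theorems 2.7 and 6.1]{Lan04}, see also \cite{RR}}]\label{ThmLanger}
Let $X$ be a normal projective variety.
\begin{enumerate}
\item For every sheaf $E$ and all $e\gg0$, the Harder--Narasimhan factors of $F^{e*}E$ are strongly semistable.
\item A tensor product of strongly semistable sheaves is strongly semistable.
\end{enumerate}
\end{thm}

The reference \cite{Lan04} treats smooth varieties, but it allows nef polarizations. The normal case follows by pulling back to a generically \'etale alteration \cite[Theorem 4.1]{dJ}. Indeed, pullback along a separable, generically finite morphism multiplies slopes by the degree. It also preserves Harder--Narasimhan filtrations, by their uniqueness and Galois descent.

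As a consequence of Theorem \ref{ThmLanger}, for any two nonzero sheaves we have
\begin{equation}\label{EqTensor}
L_{\min}(E\otimes E'^{*})=L_{\min}(E)-L_{\max}(E').
\end{equation}
We also recall that a vector bundle $V$ on a smooth projective curve is ample if and only if $L_{\min}(V)>0$ \cite{Bar}.

\subsection{Exact forms and semipositivity theorems}

\begin{definition}
A subsheaf of $\Omega_X$ is \emph{exact} if its generic fiber is spanned over $K$ by forms $du$ with $u\in K$.
\end{definition}

The map in the next lemma is the usual second fundamental form. What we need is that its image is exact.

\begin{lemma}\label{LemmaSecond}
Let $E$ be a sheaf on a normal variety $U$, and let $W\subseteq F^*E$ be a saturated subsheaf. There is a map
\[
\beta\colon W\otimes (F^*E/W)^*\longrightarrow\Omega_U
\]
with exact image. If $\beta=0$, then $W=F^*W'$ for some saturated subsheaf $W'\subseteq E$.
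\end{lemma}

\begin{proof}
Let $\nabla$ be the canonical connection on $F^*E$. The composition
\[
W\xrightarrow{\ \nabla\ }F^*E\otimes\Omega_U\longrightarrow(F^*E/W)\otimes\Omega_U
\]
is $\OO_U$-linear, and we let $\beta$ be its adjoint.

A basis of the generic fiber of $E$ pulls back to a basis $v_1,\ldots,v_r$ of the generic fiber of $F^*E$, with $\nabla v_a=0$. After reordering, the generic fiber of $W$ has a basis of the form
\[
w_a=v_a+\sum_{b>s}u_{ab}v_b,\qquad 1\leq a\leq s,\quad u_{ab}\in k(U).
\]
Then $\nabla w_a=\sum_{b>s}v_b\otimes du_{ab}$, and the $v_b$ with $b>s$ form a basis modulo $W$. Hence the image of $\beta$ is generically spanned by the forms $du_{ab}$. If these forms vanish, then every $u_{ab}$ is a $p$-th power, and their $p$-th roots define $W'$.
\end{proof}

For a finite surjective morphism $\pi\colon Y\to X$ of normal varieties, let $\omega_{Y/X}$ be the sheaf $\cHom_X(\pi_*\OO_Y,\OO_X)$, regarded as an $\OO_Y$-module. It is reflexive of rank one, and its class is $K_Y-\pi^*K_X$.

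\begin{definition}
A \emph{crepant cover} of $X$ is a finite, surjective, purely inseparable morphism $Y\to X$ such that $Y$ is normal and $\omega_{Y/X}\cong\OO_Y$.
\end{definition}

Compositions of crepant covers are crepant covers. The next result is where the splitting enters.

\begin{proposition}\label{PropKey}
Let $X$ be a normal, projective, globally $F$-split variety. Let $\cN\subseteq\Omega_X$ be a saturated exact subsheaf of rank $s$. Then $\deg\cN\leq0$. If equality holds, then $(\det\cN)^{\otimes(p-1)}\cong\OO_X$, and $X$ has a crepant cover of degree $p^s$.
\end{proposition}

\begin{proof}
Let $du_1,\ldots,du_s$ be a basis of the generic fiber of $\cN$, and set $K'=K^p(u_1,\ldots,u_s)$. Then $[K':K^p]=p^s$. The annihilator $\cF\subseteq T_X$ of $\cN$ consists of the derivations that vanish on $K'$.

Let $Y$ be the normalization of $X$ in $K'^{1/p}$. The Frobenius of $X$ factors as
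\[
X\xrightarrow{\ \rho\ }Y\xrightarrow{\ \pi\ }X,
\]
where $\deg\pi=p^s$ and $\rho$ is the quotient by the foliation $\cF$. The canonical bundle formula for such quotients \cite{Eke}, \cite[Proposition 2.10]{PW} states that
\[
\omega_X\cong\rho^*\omega_Y\otimes(\det\cF)^{\otimes(p-1)}.
\]
Since $\rho^*\pi^*\omega_X\cong\omega_X^{\otimes p}$ and $\det\cN\cong\omega_X\otimes\det\cF$, we obtain
\begin{equation}\label{EqCanonical}
\rho^*\omega_{Y/X}\cong(\det\cN)^{\otimes(1-p)}.
\end{equation}

Restrict a splitting $F_*\OO_X\to\OO_X$ to the subalgebra $\pi_*\OO_Y$. The restriction sends $1$ to $1$, so it is a nonzero global section $\tau$ of $\omega_{Y/X}$. By \eqref{EqCanonical}, the sheaf $(\det\cN)^{\otimes(1-p)}$ has a nonzero section. Hence $\deg\cN\leq0$.

If $\deg\cN=0$, then $\rho^*\tau$ vanishes along no divisor, because $H$ is ample. The same is then true of $\tau$. Thus $\tau$ trivializes $\omega_{Y/X}$, and $\rho^*\tau$ trivializes $(\det\cN)^{\otimes(1-p)}$.
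\end{proof}

\begin{thm}\label{ThmStrong}
Let $X$ be a normal, projective, globally $F$-split variety. Then every semistable sheaf on $X$ is strongly semistable.
\end{thm}

\begin{proof}
Suppose that $E$ is semistable but not strongly semistable. By Theorem \ref{ThmLanger}(1), for some $e$ there is a nonzero, proper, saturated subsheaf $W\subseteq F^{e*}E$ such that
\begin{equation}\label{EqGap}
L_{\min}(W)>L_{\max}(F^{e*}E/W).
\end{equation}
Choose $e$ minimal with this property. We have $e\geq1$, because $E$ is semistable.

Apply Lemma \ref{LemmaSecond} to $W\subseteq F^*(F^{(e-1)*}E)$. If $\beta=0$, then $W=F^*W'$, and $W'$ satisfies \eqref{EqGap} with $e-1$ in place of $e$. This contradicts the choice of $e$, so $\beta\neq0$.

By \eqref{EqTensor} and \eqref{EqGap}, the source of $\beta$ has $\mu_{\min}>0$. Therefore the image of $\beta$ has positive degree, and so does its saturation in $\Omega_X$. This saturation is exact, contradicting Proposition \ref{PropKey}.
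\end{proof}

It follows that $L_{\min}=\mu_{\min}$ and $L_{\max}=\mu_{\max}$ on $X$. In particular, by \eqref{EqTensor}, both $\mu_{\min}$ and $\mu_{\max}$ are additive on tensor products.

\begin{thm}\label{ThmNef}
Let $X$ be a normal, projective, globally $F$-split variety. Then $\mu_{\min}(T_X)\geq0$. If $\mu_{\min}(T_X)=0$, then there is a nonzero subsheaf $\cN\subseteq\Omega_X$ with $(\det\cN)^{\otimes(p-1)}\cong\OO_X$, and $X$ has a crepant cover of degree greater than one.
\end{thm}

\begin{proof}
Assume that $\mu_{\min}(T_X)\leq0$. Let $\cF\subseteq T_X$ be the step of the Harder--Narasimhan filtration that collects the factors of positive slope, and set $\cQ=T_X/\cF$. Then $\cQ\neq0$ and $\mu_{\max}(\cQ)\leq0$.

We claim that $\cF$ is closed under Lie brackets and $p$-th powers. We may assume that $\cF\neq0$. The bracket induces an $\OO_X$-linear map $\cF\otimes\cF\to\cQ$. This map is zero, since $\mu_{\min}(\cF\otimes\cF)=2\mu_{\min}(\cF)>0$. Therefore $\xi\mapsto\xi^p$ induces an $\OO_X$-linear map $F^*\cF\to\cQ$. This map is also zero, since $\mu_{\min}(F^*\cF)=p\,\mu_{\min}(\cF)>0$. The claim follows.

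By Jacobson's correspondence, the generic fiber of $\cF$ is the space of derivations vanishing on some field $K'$ with $K^p\subseteq K'\subseteq K$. Hence its annihilator $\cN=\cQ^*$ is a saturated exact subsheaf of $\Omega_X$. Proposition \ref{PropKey} gives $\deg\cQ\geq0$.

As $\mu_{\max}(\cQ)\leq0$, the sheaf $\cQ$ is semistable of slope zero. Thus $\mu_{\min}(T_X)=0$ and $\deg\cN=0$. The remaining assertions are the equality case of Proposition \ref{PropKey}.
\end{proof}

\begin{corollary}
Let $X$ be a normal, projective, globally $F$-split variety with $K_X\cdot H^{n-1}=0$. Then $T_X$ is strongly semistable.
\end{corollary}

\begin{proof}
We have $\mu_{\min}(T_X)\geq0=\mu(T_X)$, so $T_X$ is semistable. Now apply Theorem \ref{ThmStrong}.
\end{proof}

\section{From positive slopes to rational chains}

\subsection{Ample restrictions to curves}

We want to turn positivity of slopes into ampleness on a curve. The restriction theorem of Mehta and Ramanathan does not do this directly, because a semistable bundle on a curve can become unstable under Frobenius. We control this instability with Lemma \ref{LemmaSecond}, applied on the total space of a family of curves. No splitting is used in this subsection.

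\begin{lemma}\label{LemmaPn}
Let $n\geq2$, and let $G$ be a sheaf of rank $r$ on $\PP^n$. Suppose that $\mu_{\min}(G)>r-1$ with respect to a hyperplane. Then there is a multidegree such that $G$ is ample on a general complete intersection curve of that multidegree.
\end{lemma}

\begin{proof}
Given $a_1,\ldots,a_{n-1}$, let $B$ be the product of the linear systems $|\OO(a_i)|$, and let $U\subseteq\PP^n\times B$ be the universal complete intersection. Let $\Gamma$ be the generic fiber of $U\to B$. It is a smooth curve over $k(B)$ of degree $d=a_1\cdots a_{n-1}$, and it avoids every subvariety of $\PP^n_k$ of codimension at least two. Set $V=G|_\Gamma$.

By \cite[Theorem 6.1]{MR82}, we can choose the $a_i$ so that all Harder--Narasimhan factors of $G$ remain semistable on $\Gamma$. Then
\begin{equation}\label{EqMR}
\mu_{\min}(V)=d\,\mu_{\min}(G)>(r-1)d.
\end{equation}

We claim that
\begin{equation}\label{EqOmegaU}
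\mu_{\max}(\Omega_U|_\Gamma)\leq d.
\end{equation}
Let $M_a$ be the kernel of $H^0(\PP^n,\OO(a))\otimes\OO\to\OO(a)$. The bundle $M_a(1)$ is globally generated, because the monomials of degree $a$ have linear first syzygies. The variety $U$ is the fiber product over $\PP^n$ of the bundles of lines in the $M_{a_i}$. In particular, it is smooth. The tautological line subbundles are pulled back from $B$, so they are trivial on $\Gamma$. Hence $T_{U/\PP^n}|_\Gamma$ is a quotient of $\bigoplus_iM_{a_i}|_\Gamma$. It follows that $T_U|_\Gamma(1)$ is an extension of globally generated bundles, which proves \eqref{EqOmegaU}.

Harder--Narasimhan filtrations commute with extensions of the ground field \cite[Theorem 1.3.7]{HL}, so Theorem \ref{ThmLanger} applies on $\Gamma$. For $e\gg0$, write the Harder--Narasimhan slopes of $F^{e*}V$, with multiplicities, as $p^e\lambda_1\geq\cdots\geq p^e\lambda_r$. The numbers $\lambda_i$ do not depend on $e$, and $\lambda_r=L_{\min}(V)$.

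Suppose that $\lambda_i-\lambda_{i+1}>d$, and let $W\subseteq F^{e*}V$ be the step of rank $i$ of the filtration. By \eqref{EqTensor},
\[
L_{\min}\big(W\otimes(F^{e*}V/W)^*\big)=p^e(\lambda_i-\lambda_{i+1})>d.
\]
The subbundle $W$ determines a saturated subsheaf on $U$, and we apply Lemma \ref{LemmaSecond} to it. By \eqref{EqOmegaU}, the map $\beta$ vanishes on $\Gamma$, and hence on $U$. Thus $W$ descends to $F^{(e-1)*}V$. Repeating the argument, we find that $W$ descends to a subbundle of $V$. So $V$ has a quotient whose slope is the average of $\lambda_{i+1},\ldots,\lambda_r$.

Let $i$ be the largest index with $\lambda_i-\lambda_{i+1}>d$, and take $i=0$ if there is none. Then each of $\lambda_{i+1},\ldots,\lambda_r$ is at most $\lambda_r+(r-1)d$. Therefore $\mu_{\min}(V)\leq\lambda_r+(r-1)d$. By \eqref{EqMR}, we get $\lambda_r>0$. Hence $V$ is ample, and the lemma follows from the openness of ampleness.
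\end{proof}

\begin{proposition}\label{PropRestriction}
Let $X$ be a normal projective variety, and let $E$ be a sheaf with $L_{\min}(E)>0$. Let $\Sigma\subseteq X$ be a closed subset of codimension at least two, such that $X\setminus\Sigma$ is smooth and $E$ is locally free on it. Then there are a smooth projective curve $C$ and a morphism $f\colon C\to X\setminus\Sigma$ such that $f^*E$ is ample.
\end{proposition}

\begin{proof}
If $n=1$, take $C=X$. Assume that $n\geq2$. Replacing $H$ by a multiple, we may choose a finite separable morphism $\nu\colon X\to\PP^n$ with $\nu^*\OO(1)=\OO_X(H)$.

Set $G_e=\nu_*F^{e*}E$. The rank of $G_e$ does not depend on $e$. By duality,
\[
G_e^*\cong\nu_*\big(F^{e*}E^*\otimes\omega_{X/\PP^n}\big).
\]
Let $W\subseteq G_e^*$ be the maximal destabilizing subsheaf. Then $\nu^*W$ is semistable, because $\nu$ is separable. By adjunction it has a nonzero map to $F^{e*}E^*\otimes\omega_{X/\PP^n}$. Therefore
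\[
-(\deg\nu)\,\mu_{\min}(G_e)=\mu(\nu^*W)\leq-p^eL_{\min}(E)+\deg\omega_{X/\PP^n}.
\]
Hence $\mu_{\min}(G_e)$ tends to infinity with $e$.

For large $e$, Lemma \ref{LemmaPn} gives a curve $\Gamma\subseteq\PP^n\setminus\nu(\Sigma)$ on which $G_e$ is ample. Let $C$ be the normalization of a component of $\nu^{-1}(\Gamma)$ that dominates $\Gamma$, and let $f\colon C\to X$ be the natural map. Since $\nu$ is finite, the map $\nu^*G_e\to F^{e*}E$ is surjective along $f(C)$. Thus $F^{e*}f^*E$ is ample, and so is $f^*E$.
\end{proof}

\subsection{A criterion for rational chain connectedness}

A proper variety $Z$ is \emph{rationally chain connected} if any two closed points of $Z$ can be joined by a chain of rational curves, and this remains true over every algebraically closed extension of $k$. The next lemma is a form of Mori's bend-and-break. Free curves of positive genus are studied more broadly in \cite{Gou}.

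\begin{lemma}\label{LemmaChains}
Let $Y$ be a smooth quasi-projective variety. Let $f\colon C\to Y$ be a morphism from a smooth projective curve, with $f^*T_Y$ ample. Then:
\begin{enumerate}
\item $H^0(Y,\Omega_Y^{\otimes m})=0$ for all $m\geq1$;
\item if $\phi\colon Y\to Z$ is a dominant morphism to a projective variety, then $Z$ is rationally chain connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be the genus of $C$. Precomposing $f$ with an iterate of the $k$-linear Frobenius does not change the genus, so we may assume that $\mu_{\min}(f^*T_Y)>2g$. Then
\[
H^1\big(C,f^*T_Y(-c_1-c_2)\big)=0
\]
for all $c_1,c_2\in C$. By deformation theory \cite[II.1.7 and II.3.5]{Kol}, the scheme $\Hom(C,Y)$ is smooth at $[f]$. For $c_1\neq c_2$, the evaluation map to $Y\times Y$ is also smooth at $[f]$. Let $M$ be an irreducible open neighborhood of $[f]$ such that $h^*T_Y$ is ample for every $[h]\in M$.

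A section of $\Omega_Y^{\otimes m}$ vanishes along $h(C)$ for every $[h]\in M$. These curves cover a dense subset of $Y$, which proves (1).

The hypotheses of (2) persist under extension of $k$, so it suffices to join two closed points $z_1,z_2\in Z$. The morphism
\begin{align*}
C\times C\times M&\longrightarrow C\times C\times Z\times Z,\\
(c_1,c_2,h)&\longmapsto\big(c_1,c_2,\phi h(c_1),\phi h(c_2)\big)
\end{align*}
is dominant, so its image contains a dense open set. Fix $c\in C$. Choose an irreducible curve through $(c,c,z_1,z_2)$ that meets this open set. Then choose a curve in $C\times C\times M$ that dominates it, and let $B$ be the smooth projective model of the latter.

We obtain morphisms $\gamma_i\colon B\to C$ and $\zeta_i\colon B\to Z$ for $i=1,2$, a rational map $\psi\colon B\times C\dashrightarrow Z$, and a point $b_0\in B$ such that
\[
\gamma_i(b_0)=c,\qquad \zeta_i(b_0)=z_i,\qquad \psi(b,\gamma_i(b))=\zeta_i(b)\ \text{ for general }b\in B.
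\]
Resolve the indeterminacy of $\psi$ by a sequence of point blowups $S\to B\times C$. The fiber $\Theta$ of $S$ over $(b_0,c)$ is a point or a connected union of rational curves. The graph of $\gamma_i$ lifts to a morphism $B\to S$. This lift sends $b_0$ into $\Theta$, and its composition with $S\to Z$ is $\zeta_i$. Hence the image of $\Theta$ in $Z$ contains $z_1$ and $z_2$.
\end{proof}

\begin{thm}\label{ThmCriterion}
Let $X$ be a normal, projective, globally $F$-split variety. The following are equivalent:
\begin{enumerate}
\item $H^0(X,\Omega_X^{\otimes m})=0$ for all $m\geq1$;
\item $\mu_{\min}(T_X)>0$;
\item there is a morphism $f\colon C\to X_{\reg}$ from a smooth projective curve, with $f^*T_X$ ample.
\end{enumerate}
If these conditions hold and $X\dashrightarrow Z$ is a dominant rational map to a proper variety, then $Z$ is rationally chain connected.
\end{thm}

\begin{proof}
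If (2) fails, Theorem \ref{ThmNef} gives a subsheaf $\cN\subseteq\Omega_X$ of some rank $s\geq1$ with $(\det\cN)^{\otimes(p-1)}$ trivial. Antisymmetrization embeds $\det\cN$ in $\Omega_X^{\otimes s}$. So $\Omega_X^{\otimes s(p-1)}$ has a nonzero section, and (1) fails.

If (2) holds, then $L_{\min}(T_X)>0$ by Theorem \ref{ThmStrong}, and Proposition \ref{PropRestriction} gives (3). Lemma \ref{LemmaChains}(1) shows that (3) implies (1).

For the last assertion, Chow's lemma allows us to assume that $Z$ is projective. Let $\Sigma$ be the union of the singular locus of $X$ and the indeterminacy locus of $X\dashrightarrow Z$. It has codimension at least two. Proposition \ref{PropRestriction} gives a curve in $X\setminus\Sigma$ on which $T_X$ is ample. Now apply Lemma \ref{LemmaChains}(2) to $X\setminus\Sigma\to Z$.
\end{proof}

\section{Globally $F$-regular varieties}

\subsection{Crepant covers and the main theorem}

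A globally $F$-regular variety need not satisfy the conditions of Theorem \ref{ThmCriterion}; see Example \ref{ExToric}. We show that one of its crepant covers does. The proof of part (2) below is one half of the transformation rule for the $F$-signature due to Carvajal-Rojas \cite{CR}, and we include it for completeness.

\begin{lemma}\label{LemmaCrepant}
Let $X$ be a normal projective variety, and let $\pi\colon Y\to X$ be a crepant cover.
\begin{enumerate}
\item If $X$ is globally $F$-split, then so is $Y$.
\item If $X$ is globally $F$-regular, then $\deg\pi$ is bounded by a constant that depends only on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau\colon\pi_*\OO_Y\to\OO_X$ be a generator of $\omega_{Y/X}$. For every sufficiently large power $q$ of $p$, we have
\[
\OO_X\subseteq\OO_Y\subseteq\OO_Y^{1/p}\subseteq\OO_X^{1/q}.
\]

(1) Let $\sigma\colon\OO_X^{1/q}\to\OO_X$ be a splitting. Since $\tau$ is a free generator of $\omega_{Y/X}$, adjunction gives an $\OO_Y$-linear map $\psi\colon\OO_Y^{1/p}\to\OO_Y$ with $\tau\circ\psi=\sigma|_{\OO_Y^{1/p}}$. The element $\psi(1)$ lies in $H^0(Y,\OO_Y)=k$, and $\tau(\psi(1))=1$. Hence $\psi(1)\neq0$, and $Y$ is globally $F$-split. We also see that $\tau(1)\neq0$, so we may rescale $\tau$ to have $\tau(1)=1$.

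(2) Fix a very ample line bundle $L$ on $X$. The rings
\[
R=\bigoplus_{m\geq0}H^0(X,L^m)\subseteq S=\bigoplus_{m\geq0}H^0(Y,\pi^*L^m)
\]
are normal of dimension $n+1$. The $R$-module $S$ is finite of rank $\deg\pi$, and $S\subseteq R^{1/q}$ for $q\gg0$. Moreover,
\[
\Hom_R(S,R)=\bigoplus_{m\in\ZZ}\Hom_X(\pi_*\OO_Y,L^m)=S\cdot\tau,
\]
where $\tau$ has degree zero and $\tau(1)=1$.

Localize at the homogeneous maximal ideal of $R$, and keep the same notation. Both rings are now local with residue field $k$. For every $u\in S$, the elements $u$ and $\tau(u)$ have the same image in $k$.

Let $a_q$ be the largest rank of a free direct summand of the $R$-module $R^{1/q}$. Choose $g_j\in R^{1/q}$ and $\varphi_i\in\Hom_R(R^{1/q},R)$, for $1\leq i,j\leq a_q$, with $\varphi_i(g_j)=\delta_{ij}$. There are elements $u_{ij}\in S$ such that
\[
\varphi_i(g_jb)=\tau(u_{ij}b)\qquad\text{for all }b\in S.
\]
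Taking $b=1$, we see that the matrix $(u_{ij})$ reduces to the identity over $k$. It is therefore invertible.

Suppose that $\sum_jg_jb_j=0$ with $b_j\in S$. Then $\tau\big(b\sum_ju_{ij}b_j\big)=0$ for all $b\in S$ and all $i$. Since $\tau$ is a free generator, $\sum_ju_{ij}b_j=0$ for all $i$, and so every $b_j$ is zero. Thus the $g_j$ are linearly independent over $S$, and
\[
a_q\leq\rk_S R^{1/q}=\frac{q^{n+1}}{\deg\pi}.
\]
Since $R$ is strongly $F$-regular, the number $s=\liminf_q a_q/q^{n+1}$ is positive \cite{AL}. We conclude that $\deg\pi\leq1/s$.
\end{proof}

\begin{thm}\label{ThmRCC}
Let $X$ be a globally $F$-regular projective variety. Then $X$ has a crepant cover $Y$ that satisfies the conditions of Theorem \ref{ThmCriterion}. Consequently, if $X\dashrightarrow Z$ is a dominant rational map to a proper variety, then $Z$ is rationally chain connected. In particular, $X$ is rationally chain connected.
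\end{thm}

\begin{proof}
By Lemma \ref{LemmaCrepant}(2), we can choose a crepant cover $Y\to X$ of maximal degree. By Lemma \ref{LemmaCrepant}(1), the normal projective variety $Y$ is globally $F$-split. By maximality, $Y$ has no crepant cover of degree greater than one. Theorem \ref{ThmNef} then gives $\mu_{\min}(T_Y)>0$. Now apply Theorem \ref{ThmCriterion} to $Y\to X\dashrightarrow Z$.
\end{proof}

\begin{corollary}
Let $Z$ be a smooth, projective, geometrically connected variety over $\FF_q$. Suppose that $Z_{\overline{\FF}_q}$ is dominated by a globally $F$-regular projective variety. Then $\#Z(\FF_q)\equiv1\pmod q$.
\end{corollary}

\begin{proof}
By Theorem \ref{ThmRCC}, the Chow group of zero-cycles of $Z$ is $\ZZ$ over every algebraically closed extension of $\FF_q$. Esnault \cite{Esn} proved that this implies the congruence.
\end{proof}

\subsection{Examples}

Our first example shows that the cover in Theorem \ref{ThmRCC} is needed.

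\begin{example}\label{ExToric}
Let $X$ be the projective toric surface whose rays are spanned by $\pm(1,0)$ and $\pm(1,p)$. Like every projective toric variety, it is globally $F$-regular. Let $y$ be the character with exponent $(0,1)$. The divisor of $y$ is divisible by $p$, so $dy/y$ is a nonzero section of $\Omega_X$. Hence $\mu_{\min}(T_X)=0$. Adjoining $y^{1/p}$ gives the crepant cover $\PP^1\times\PP^1\to X$.
\end{example}

Next, we show that the splitting in Theorem \ref{ThmNef} cannot be replaced by ampleness of $-K_X$.

\begin{example}\label{ExFano}
Let $m\geq p$, and let $X\subseteq\PP^m\times\PP^m$ be defined by $\sum_ix_iy_i^p=0$. This variety is smooth, and $\omega_X^{-1}=\OO(m,m+1-p)$ is ample. The conormal bundle $\OO(-1,-p)$ maps into the cotangent bundle of the first factor. The quotient is a subbundle $\cN\subseteq\Omega_X$ with $\det\cN=\OO(-m,p)$.

Let $H$ have bidegree $(a,1)$. Then $\deg\cN$ is a polynomial in $a$ with leading term $\binom{2m-2}{m}p^2a^m$. Therefore $\mu_{\min}(T_X)<0$ for $a\gg0$.
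\end{example}

\section{Lyubeznik numbers of globally $F$-split varieties}

\subsection{A Bochner principle}

\begin{thm}\label{ThmBochner}
Let $X$ be a normal, projective, globally $F$-split variety of dimension $n$, and let $E$ be a subsheaf of $\Omega_X^{\otimes m}$ for some $m$. Then the evaluation map $H^0(X,E)\otimes_k\OO_X\to E$ is injective. In particular,
\[
\dim_kH^0(X,\Omega_X^i)\leq\binom ni\qquad\text{for all }i.
\]
\end{thm}

\begin{proof}
By Theorems \ref{ThmStrong} and \ref{ThmNef}, we have $\mu_{\max}(\Omega_X^{\otimes m})=m\,\mu_{\max}(\Omega_X)\leq0$. Let $G\subseteq E$ be the saturation of the image of the evaluation map, and let $s$ be its rank. Choose $s$ sections that are generically independent. They define an injection $\OO_X^{\oplus s}\to G$.

Since $\deg G\leq0$, the determinant of this injection vanishes along no divisor. So it is an isomorphism of reflexive sheaves, and $H^0(X,E)=H^0(X,G)$ has dimension $s$. This proves the first assertion. The second follows, because $\Omega_X^i$ has rank $\binom ni$ and embeds in $\Omega_X^{\otimes i}$ by antisymmetrization.
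\end{proof}

Hodge symmetry fails in positive characteristic, so Theorem \ref{ThmBochner} does not directly bound the cohomology of $\OO_X$. The following consequence of standard facts on crystalline cohomology serves as a substitute.

\begin{lemma}\label{LemmaSlopes}
Let $X$ be a smooth projective variety of dimension $n$, and let $b_i$ be the rank of $H^i_{\et}(X,\ZZ_p)$. Then $b_i\leq\dim_kH^0(X,\Omega_X^i)$.
\end{lemma}

\begin{proof}
We may assume that $i\leq n$, since otherwise $b_i=0$. The number $b_i$ is the multiplicity of the Frobenius slope $0$ in $H^i_{\crys}(X)[1/p]$ \cite[II.5]{Ill}. By hard Lefschetz for crystalline slopes \cite{KM,Suh}, it is also the multiplicity of the slope $n-i$ in $H^{2n-i}_{\crys}(X)[1/p]$.

The Newton polygon of the latter group lies on or above the Hodge polygon, which has slope $a$ with multiplicity $\dim_kH^{2n-i-a}(X,\Omega_X^a)$ \cite[Theorem 8.39]{BO}. All slopes of this Hodge polygon are at least $n-i$. It follows that $b_i\leq\dim_kH^n(X,\Omega_X^{n-i})$. By Serre duality, the right-hand side equals $\dim_kH^0(X,\Omega_X^i)$.
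\end{proof}

\subsection{The Lyubeznik table}

Write a projective scheme $X$ as $\operatorname{Proj}(R)$, where $R=A/I$ is a standard graded quotient of a polynomial ring $A$ in $N$ variables. The Lyubeznik numbers of $X$ are
\[
\lambda_{i,j}(X)=\dim_k\operatorname{Ext}^i_A\big(k,H^{N-j}_I(A)\big).
\]
They do not depend on the embedding \cite{WZhang}.

Suppose that $X$ is connected, Cohen--Macaulay and globally $F$-split, of dimension $n\geq1$. By \cite[Section 5]{DGN}, we have $\lambda_{n+1,n+1}(X)=1$ and
\begin{equation}\label{EqDGN}
\lambda_{0,j}(X)=\lambda_{n+2-j,\,n+1}(X)=\dim_kH^{j-1}(X,\OO_X)\qquad\text{for }2\leq j\leq n,
\end{equation}
and all other Lyubeznik numbers vanish; see also \cite{BB}. The index in \eqref{EqDGN} comes from the isomorphism $H^j_\m(R)_0\cong H^{j-1}(X,\OO_X)$. It differs by one from the index printed in the arXiv version of \cite{DGN}.

\begin{thm}\label{ThmLyu}
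Let $X$ be a smooth, projective, globally $F$-split variety of dimension $n\geq1$. Let $b_i$ be the rank of $H^i_{\et}(X,\ZZ_p)$, and let $t_i$ be the minimal number of generators of its torsion subgroup. Then:
\begin{enumerate}
\item $b_i\leq\binom ni$ for all $i$;
\item $\lambda_{0,j}(X)=b_{j-1}+t_{j-1}+t_j$ for $2\leq j\leq n$;
\item $|\chi(X,\OO_X)|\leq2^{n-1}$;
\item if $\chi(X,\OO_X)\neq0$, then $\pi_1^{\et}(X)$ has order at most $2^{n-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Lemma \ref{LemmaSlopes} and Theorem \ref{ThmBochner}.

Since $X$ is globally $F$-split, Frobenius acts injectively on $H^i(X,\OO_X)$, and hence bijectively. The Artin--Schreier sequence and the universal coefficient theorem give
\begin{equation}\label{EqUCT}
\dim_kH^i(X,\OO_X)=\dim_{\FF_p}H^i_{\et}(X,\FF_p)=b_i+t_i+t_{i+1}.
\end{equation}
Together with \eqref{EqDGN}, this proves (2).

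In the alternating sum of \eqref{EqUCT} the torsion terms cancel, so $\chi(X,\OO_X)=\sum_i(-1)^ib_i$. By (1), the sum of the $b_i$ over even $i$ is at most $2^{n-1}$, and so is the sum over odd $i$. This proves (3).

Finally, let $X'\to X$ be a connected finite \'etale cover of degree $D$. A Frobenius splitting of $X$ pulls back to one of $X'$, and $\chi(X',\OO_{X'})=D\cdot\chi(X,\OO_X)$. Applying (3) to $X'$, we get $D\leq2^{n-1}$ whenever $\chi(X,\OO_X)\neq0$. This proves (4).
\end{proof}

\begin{example}\label{ExSR}
If $X$ is an ordinary abelian variety of dimension $n$, then $t_i=0$ and $b_i=\binom ni$. Thus $\lambda_{0,j}(X)=\binom{n}{j-1}$ for $2\leq j\leq n$, and the bounds are attained.

On the other hand, let $X$ be the projective Stanley--Reisner scheme of a triangulated closed orientable surface of genus $g$. It is Cohen--Macaulay and globally $F$-split of dimension two, and its $p$-adic cohomology is torsion-free. However, $\lambda_{0,2}(X)=2g$ and $\chi(X,\OO_X)=2-2g$. So Theorem \ref{ThmLyu} does not extend to all the schemes covered by \eqref{EqDGN}.
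\end{example}

\begin{thebibliography}{GLP{\etalchar{+}}15}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[AL03]{AL}
I.~M. Aberbach and G.~J. Leuschke.
The $F$-signature and strong $F$-regularity.
{\em Math. Res. Lett.}, 10:51--56, 2003.

\bibitem[Bar71]{Bar}
C.~M. Barton.
Tensor products of ample vector bundles in characteristic $p$.
{\em Amer. J. Math.}, 93:429--438, 1971.

\bibitem[BB05]{BB}
M.~Blickle and R.~Bondu.
Local cohomology multiplicities in terms of \'etale cohomology.
{\em Ann. Inst. Fourier}, 55:2239--2256, 2005.

\bibitem[BO78]{BO}
P.~Berthelot and A.~Ogus.
{\em Notes on crystalline cohomology}.
Princeton University Press, 1978.

\bibitem[Cam92]{Cam}
F.~Campana.
Connexit\'e rationnelle des vari\'et\'es de Fano.
{\em Ann. Sci. \'Ecole Norm. Sup.}, 25:539--545, 1992.

\bibitem[CDP15]{CDP}
F.~Campana, J.-P. Demailly, and T.~Peternell.
Rationally connected manifolds and semipositivity of the Ricci curvature.
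In {\em Recent advances in algebraic geometry}, London Math. Soc. Lecture Note Ser. 417, 2015.

\bibitem[CP19]{CP}
F.~Campana and M.~P\u{a}un.
Foliations with positive slopes and birational stability of orbifold cotangent bundles.
{\em Publ. Math. IH\'ES}, 129:1--49, 2019.

\bibitem[CR22]{CR}
J.~Carvajal-Rojas.
Finite torsors over strongly $F$-regular singularities.
{\em \'Epijournal G\'eom. Alg\'ebrique}, 6, 2022.

\bibitem[DGN21]{DGN}
A.~De~Stefani, E.~Grifo, and L.~N\'u\~nez-Betancourt.
Local cohomology and Lyubeznik numbers of $F$-pure rings.
{\em J. Algebra}, 571:316--338, 2021.

\bibitem[dJ96]{dJ}
A.~J. de~Jong.
Smoothness, semi-stability and alterations.
{\em Publ. Math. IH\'ES}, 83:51--93, 1996.

\bibitem[Eke87]{Eke}
T.~Ekedahl.
Foliations and inseparable morphisms.
In {\em Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, Part 2, 1987.

\bibitem[Esn03]{Esn}
H.~Esnault.
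Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point.
{\em Invent. Math.}, 151:187--191, 2003.

\bibitem[GLPSTZ15]{GLPSTZ}
Y.~Gongyo, Z.~Li, Zs.~Patakfalvi, K.~Schwede, H.~Tanaka, and R.~Zong.
On rational connectedness of globally $F$-regular threefolds.
{\em Adv. Math.}, 280:47--78, 2015.

\bibitem[Gou16]{Gou}
F.~Gounelas.
Free curves on varieties.
{\em Doc. Math.}, 21:287--308, 2016.

\bibitem[HL10]{HL}
D.~Huybrechts and M.~Lehn.
{\em The geometry of moduli spaces of sheaves}.
Cambridge University Press, second edition, 2010.

\bibitem[HM07]{HM}
C.~D. Hacon and J.~McKernan.
On Shokurov's rational connectedness conjecture.
{\em Duke Math. J.}, 138:119--136, 2007.

\bibitem[Ill79]{Ill}
L.~Illusie.
Complexe de de Rham--Witt et cohomologie cristalline.
{\em Ann. Sci. \'Ecole Norm. Sup.}, 12:501--661, 1979.

\bibitem[KM74]{KM}
N.~M. Katz and W.~Messing.
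Some consequences of the Riemann hypothesis for varieties over finite fields.
{\em Invent. Math.}, 23:73--77, 1974.

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori.
Rational connectedness and boundedness of Fano manifolds.
{\em J. Differential Geom.}, 36:765--779, 1992.

\bibitem[Kol96]{Kol}
J.~Koll\'ar.
{\em Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem[KV23]{KV}
J.~Krah and C.~Vial.
On proper splinters in positive characteristic.
arXiv:2309.02511, 2023.

\bibitem[Lan04]{Lan04}
A.~Langer.
Semistable sheaves in positive characteristic.
{\em Ann. of Math.}, 159:251--276, 2004.

\bibitem[Lan15]{Lan15}
A.~Langer.
Generic positivity and foliations in positive characteristic.
{\em Adv. Math.}, 277:1--23, 2015.

\bibitem[Miy87]{Miy}
Y.~Miyaoka.
Deformations of a morphism along a foliation and applications.
In {\em Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, Part 1, 1987.

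\bibitem[MR82]{MR82}
V.~B. Mehta and A.~Ramanathan.
Semistable sheaves on projective varieties and their restriction to curves.
{\em Math. Ann.}, 258:213--224, 1982.

\bibitem[MR83]{MR83}
V.~B. Mehta and A.~Ramanathan.
Homogeneous bundles in characteristic $p$.
In {\em Algebraic geometry: open problems}, Lecture Notes in Math. 997, 1983.

\bibitem[Ou23]{Ou}
W.~Ou.
On generic nefness of tangent sheaves.
{\em Math. Z.}, 304, 2023.

\bibitem[PW22]{PW}
Zs.~Patakfalvi and J.~Waldron.
Singularities of general fibers and the LMMP.
{\em Amer. J. Math.}, 144:505--540, 2022.

\bibitem[PZ21]{PZ}
Zs.~Patakfalvi and M.~Zdanowicz.
Ordinary varieties with trivial canonical bundle are not uniruled.
{\em Math. Ann.}, 380:1767--1799, 2021.

\bibitem[RR84]{RR}
S.~Ramanan and A.~Ramanathan.
Some remarks on the instability flag.
{\em Tohoku Math. J.}, 36:269--291, 1984.

\bibitem[SB92]{SB}
N.~I. Shepherd-Barron.
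Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds.
{\em Ast\'erisque}, 211:103--114, 1992.

\bibitem[SS10]{SS}
K.~Schwede and K.~E. Smith.
Globally $F$-regular and log Fano varieties.
{\em Adv. Math.}, 224:863--894, 2010.

\bibitem[Suh12]{Suh}
J.~Suh.
Symmetry and parity in Frobenius action on cohomology.
{\em Compos. Math.}, 148:295--303, 2012.

\bibitem[Zha06]{QZhang}
Q.~Zhang.
Rational connectedness of log $\mathbb{Q}$-Fano varieties.
{\em J. Reine Angew. Math.}, 590:131--142, 2006.

\bibitem[Zha11]{WZhang}
W.~Zhang.
Lyubeznik numbers of projective schemes.
{\em Adv. Math.}, 228:575--616, 2011.

\end{thebibliography}

\end{document}
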